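\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\GL}{{\rm GL}^+(2)}
\newcommand{\WeH}{W_{\rm eH}}
\newcommand{\id}{1\!\!1}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Energy minimizers in plane elastostatics need not be weak solutions:\\
branch points, vanishing Jacobians and non-integrable stress}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider smooth, objective, isotropic and polyconvex planar energies with the two-sided growth
\[
W(F)\asymp 1+\|F\|^p+\|F^{-1}\|^6\det F,\qquad p>2 .
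\]
The main result is that such an energy can have a unique minimizer which does not satisfy the Euler--Lagrange equation in the weak sense. The domain is the unit disc, the boundary values are a small multiple of $x\mapsto x^2$ in complex notation, and the minimizer is the same multiple of $|x|^{-4/7}x^2$. Its Jacobian vanishes at the centre, and its first Piola--Kirchhoff stress is not integrable there. The energy obeys Ball's stress control conditions and may be chosen equal to the exponentiated Hencky energy on any given compact set of deformation gradients. This gives a negative answer to the planar versions of two problems of Ball. For a second class of energies, which blow up at any prescribed polynomial rate as $\det F\to0$, we show that the failure occurs for an open set of Dirichlet data, and also in a mixed problem whose data come from a diffeomorphism. It is then accompanied by a Lavrentiev gap. All these minimizers preserve orientation, but they are not injective.
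\end{abstract}

\section{Introduction}

\subsection{Motivation}
Neff, Lankeit, Ghiba, Martin and Steigmann \cite{NLGMS} studied the planar exponentiated Hencky energy
\begin{equation}\label{weh}
\WeH(F)=\frac{\mu}{k}\,e^{k\|{\rm dev}_2\log U\|^2}+\frac{\kappa}{2\widehat k}\,e^{\widehat k\,[{\rm tr}(\log U)]^2},\qquad U=\sqrt{F^TF},\quad \mu,\kappa>0 .
\end{equation}
They proved polyconvexity for $k\ge\frac13$, $\widehat k\ge\frac18$ (see \cite{GNS} for $k\geq\frac14$), coercivity, and the existence of minimizers of
\[
I(\varphi)=\int_\Omega W(\nabla\varphi)\,dx
\]
for $W=\WeH$. They also pointed out the step that is missing. No bound $\det\nabla\varphi\ge c>0$ is available, and so it is not known whether a minimizer is a \emph{weak solution} of the equilibrium equation. With the first Piola--Kirchhoff stress $S_1=DW$, this means
\begin{equation}\label{EL}
S_1(\nabla\varphi)\in L^1_{\rm loc}(\Omega),\qquad \int_\Omega\langle S_1(\nabla\varphi),\nabla\psi\rangle\,dx=0\quad\text{for all }\psi\in C_c^\infty(\Omega,\R^2).
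\end{equation}
The same step is missing throughout the existence theory founded by Ball \cite{Ball77}. Problems 5 and 6 of his list \cite{Ball02} ask whether, under reasonable growth conditions, minimizers satisfy \eqref{EL} and have Jacobian bounded away from zero. We show that in the plane both answers are negative.

\subsection{Equilibrium equations and singular minimizers}
Ball \cite[Theorem 2.4]{Ball02} derived two substitutes for \eqref{EL}, the spatial equilibrium equation and the energy-momentum equation, from the stress control conditions
\begin{equation}\label{control}
\|DW(F)F^T\|+\|F^TDW(F)\|\le C\,(1+W(F)).
\end{equation}
One-dimensional minimizers which violate their Euler--Lagrange equation were found by Ball and Mizel \cite{BM}.

Two earlier constructions are close to ours. Bauman, Owen and Phillips \cite{BOP} used boundary values which cover a circle twice. They obtained equivariant equilibria whose Jacobian vanishes at the centre, without showing that these minimize the energy among all deformations; see also \cite{Bevan}. Foss, Hrusa and Mizel \cite{FHM} found a Lavrentiev gap for maps between sectors, with the singularity at a corner whose image is prescribed. Their energy is built from a power of $\|F\|^2-2\det F$, and their extremals are power maps. We take the boundary values from the first construction, and we apply the integrand of the second to the \emph{inverse} deformation. In our problem the singular point is interior, and neither its position nor its image is prescribed.

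Other Lavrentiev gaps in elasticity are given in \cite{AKM,BHMR}. Guerra and Tione \cite{GT} recently found a singular Lipschitz minimizer $\R^2\to\R^6$ of a strongly polyconvex functional. Their integrand is finite everywhere and has bounded second derivatives, so the Euler--Lagrange equation holds in that example.

\subsection{Approach of this paper}
The main result is Theorem \ref{main}. It gives an energy with standard growth which satisfies \eqref{control}, and identifies its unique minimizer, for which \eqref{EL} fails. The proof rests on a sharp inequality for double coverings of the disc (Proposition \ref{sharp}). Every competitor $\varphi$ has exactly one branch value $b$. We apply Stokes' formula to $(\varphi-b)^{-1/2}$ and obtain a boundary term which does not depend on $b$. This is what allows a comparison with competitors that have no symmetry.

In Section \ref{persist} we give up \eqref{control} and obtain a statement which is stable under perturbation: \emph{every} deformation of low energy has non-integrable stress (Theorem \ref{low}). The consequences for the Dirichlet problem and the mixed problem are drawn in Theorem \ref{static}.

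As in the existence theorem of \cite{NLGMS}, admissible deformations preserve orientation but need not be injective. Our examples use this freedom in an essential way. They also modify $\WeH$ at large strains. We do not decide the two problems for injective minimizers, or for the unmodified energy \eqref{weh}.

\subsection{Notation}
We identify $\R^2$ with $\C$, write $B(a,r)$ for open discs and put $\Omega=B(0,1)$. The mean value of $u$ over $B$ is $[u]_B$. For $F\in\GL$ with singular values $\lambda_1\ge\lambda_2$ and Frobenius norm $\|F\|$ we set
\[
J=\det F,\qquad K=\frac{\lambda_1}{\lambda_2},\qquad \K=\frac{\|F\|^2}{2J}=\frac12\Big(K+\frac1K\Big),
\]
\[
\Psi=\frac{(\lambda_1-\lambda_2)^6}{J^5}=\frac{(\|F\|^2-2J)^3}{J^5},\qquad \Theta=\frac{\|F\|^6}{J^5}=J\,\|F^{-1}\|^6 .
\]
The same letters denote these functions evaluated at $\nabla\varphi$. Note that $|\varphi_{\bar x}|=\frac12(\lambda_1-\lambda_2)$, where $\varphi_{\bar x}=\frac12(\partial_1+i\partial_2)\varphi$, and that
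\begin{equation}\label{KT}
\Psi\le\Theta,\qquad K\le2\K=\Theta^{1/5}\|F\|^{4/5}\le\Theta+\|F\| .
\end{equation}
Energies equal $+\infty$ for $J\le0$. They are \emph{polyconvex} if they are convex functions of $(F,J)\in\R^{2\times2}\times(0,\infty)$. We fix $p>2$ and let
\[
\A=\{\varphi\in W^{1,p}(\Omega,\R^2):\ \det\nabla\varphi>0\ \text{a.e.}\}.
\]
Maps in $\A$ are H\"older continuous on $\overline\Omega$ and obey the area formula \cite{MM}. A \emph{branch point} is an interior point at which a map is not locally injective.

\section{Preliminary results}

\subsection{Polyconvex energies}
\begin{lemma}\label{persp}
For $\ell\ge0$ and $n\ge1$ the function $(\|F\|^2-\ell J)_+^n/J^{2n-1}$ is polyconvex. In particular $\K$, $\Psi$ and $\Theta$ are polyconvex.
\end{lemma}
\begin{proof}
The function equals $J\,G(F/J,1/J)$ with the convex function $G(X,d)=(\|X\|^2-\ell d)_+^n$. The perspective of a convex function is convex.
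\end{proof}

From now on we fix $k\ge\frac13$, $\widehat k\ge\frac18$ and a compact set $\mathcal C\subset\GL$. After enlarging $\mathcal C$ we may assume that it contains a neighbourhood of ${\rm SO}(2)$. By $\chi$ we denote a smooth, convex, nondecreasing function which vanishes on $(-\infty,T]$ and has $\chi'=1$ on $[T+1,\infty)$. Here $T>0$ is taken so large that every term $\chi(\cdot)$ below vanishes on $\mathcal C$.

\begin{lemma}\label{trunc}
There is a smooth, objective, isotropic, polyconvex energy
\[
V(F)=V_{\rm iso}(\K)+V_{\rm vol}(J)+\chi(\|F\|^p)
\]
with $V=\WeH$ on $\mathcal C$ and $V\ge V(\id)>0$, where $V_{\rm iso}$ is nondecreasing and $V_{\rm iso}'$, $V_{\rm vol}'$ are bounded. Consequently
\begin{equation}\label{Vb}
V+\|DV\,F^T\|+\|F^TDV\|\le C\,(1+\K+\|F\|^p).
\end{equation}
\end{lemma}
\begin{proof}
Write $\WeH=W_{\rm iso}(\K)+W_{\rm vol}(J)$. With $\K=\cosh s$ we have $W_{\rm iso}=\frac\mu k e^{ks^2/2}$. This function is smooth on $[1,\infty)$, with derivative $\mu s\,e^{ks^2/2}/\sinh s>0$ with respect to $\K$. The derivative increases with $s$, because $\coth s\le \frac1s+\frac s3\le\frac1s+ks$. The function $W_{\rm vol}$ is convex for $\widehat k\ge\frac18$ \cite{NLGMS} and has its minimum at $J=1$.

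Define $V_{\rm iso}$ and $V_{\rm vol}$ by keeping the value and the first derivative at $1$, and multiplying the second derivative by a cut-off in $C_c^\infty((0,\infty),[0,1])$ which equals one on a sufficiently large interval around $1$. Extend $V_{\rm iso}$ affinely to arguments below $1$. All claims follow, by Lemma \ref{persp}.
\end{proof}

We shall use Ball's existence theory in the following form; see \cite{Ball77} and \cite[Chapter 7]{Ciarlet}.

\begin{theorem}\label{ball}
Let $W$ be polyconvex with $W\ge c\,(\|F\|^p+J^{-q})-C$ for some $c,q>0$. If $\varphi_j\rightharpoonup\varphi$ in $W^{1,p}$ and $I(\varphi_j)\le E<\infty$, then $\varphi\in\A$, $I(\varphi)\le E$, and the Jacobians converge weakly in $L^{p/2}$. Moreover, $I$ attains its minimum under Dirichlet conditions on a nonempty open part of $\partial\Omega$, provided that some competitor has finite energy.
\end{theorem}

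\subsection{Branch points}
\begin{theorem}[Iwaniec and \v Sver\'ak \cite{IS}]\label{stoilow}
Let $B$ be a disc and let $\varphi\in W^{1,p}(B,\R^2)$ have $J>0$ a.e.\ and $K\in L^1(B)$. Then $\varphi=f\circ g$, where $g$ is a homeomorphism of $B$ onto a plane domain and $f$ is holomorphic.
\end{theorem}
Since $\varphi$ is bounded and nonconstant, $g(B)\ne\C$. By the Riemann mapping theorem we may therefore assume that $g(B)=\Omega$ and that $g$ vanishes at a chosen point. The branch points of $\varphi$ are the zeros of $f'\circ g$, and they are isolated. Away from them $g$ is locally in $W^{1,p}$ and has the same distortion $K$ as $\varphi$.

\begin{theorem}[Gr\"otzsch; see {\cite[Chapter II]{LV}}]\label{gr}
Let $E\subset\Omega$ be a closed Jordan domain which contains $0$ and a point $\zeta\neq0$. If $\Omega\setminus E$ is conformally equivalent to $\{1<|w|<e^m\}$, then $m\le\log(4/|\zeta|)$.
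\end{theorem}

\begin{lemma}\label{cover}
Let $\varphi\in\A$ satisfy $K\in L^1(\Omega)$ and $\varphi(x)=x^2$ on $\partial\Omega$. Then $\varphi=f\circ g$ with a homeomorphism $g:\Omega\to\Omega$ and a Blaschke product $f$ of degree two. In particular, $\varphi$ has exactly one branch point $a$, this point is the only preimage of $b=\varphi(a)\in\Omega$, and
\begin{equation}\label{area}
\int_\Omega u(\varphi)\,J\,dx=2\int_\Omega u(y)\,dy\qquad\text{for all Borel functions }u\ge0 .
\end{equation}
\end{lemma}
\begin{proof}
By Theorem \ref{stoilow} the map $\varphi$ is open, so $|\varphi|<1$ in $\Omega$. Since $|\varphi|=1$ on $\partial\Omega$, the map $f:\Omega\to\Omega$ is proper. Hence it is a Blaschke product of some finite degree $d$. The area formula gives $\int_\Omega J=d\pi$, while the boundary values give $\int_\Omega J=2\pi$. So $d=2$, and $f$ has exactly one critical point in $\Omega$.
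\end{proof}

\section{A minimizer with non-integrable stress}

\subsection{A sharp inequality for double coverings}
The map $\varphi_*(x)=|x|^{-4/7}x^2$ belongs to $C^1(\overline\Omega)$. With $r=|x|$ it satisfies
\begin{equation}\label{star}
\lambda_1=2r^{3/7},\quad \lambda_2=\tfrac{10}{7}r^{3/7},\quad K=\tfrac75,\quad J=\tfrac{20}{7}r^{6/7},\quad \Psi=\tfrac{4}{7\cdot5^5}\,r^{-12/7}.
\end{equation}

\begin{proposition}\label{sharp}
Let $\varphi\in\A$ satisfy $\varphi(x)=x^2$ on $\partial\Omega$ and $\int_\Omega\Theta(\nabla\varphi)\,dx<\infty$. Then
\[
\int_\Omega\Psi(\nabla\varphi)\,dx\ge\frac{4\pi}{5^5},
\]
with equality if and only if $\varphi=\varphi_*$.
\end{proposition}
Some integrability hypothesis is needed here, since $\Psi$ vanishes for $\varphi(x)=x^2$.

\begin{proof}
By \eqref{KT} we may apply Lemma \ref{cover}. The function $\varphi-b$ has no zero in $\overline\Omega\setminus\{a\}$, and it winds twice around the origin along $\partial\Omega$. Hence it has a continuous square root $h$ on $\overline\Omega$, with $h(a)=0$. We choose the sign so that $h(x)=x(1-bx^{-2})^{1/2}$ on $\partial\Omega$. Expansion in powers of $x^{-2}$ gives
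\begin{equation}\label{bdry}
\oint_{\partial\Omega}\frac{dx}{h}=2\pi i\qquad\text{for every value of }b .
\end{equation}
Since $|\varphi_{\bar x}|=\frac12\Psi^{1/6}J^{5/6}$, H\"older's inequality and \eqref{area} yield
\begin{equation}\label{hold}
\int_\Omega\frac{|\varphi_{\bar x}|}{|h|^3}
\le\frac12\Big(\int_\Omega\Psi\Big)^{1/6}\Big(2\int_\Omega|y-b|^{-9/5}dy\Big)^{5/6}
\le\frac12\Big(\int_\Omega\Psi\Big)^{1/6}(20\pi)^{5/6}.
\end{equation}
In the last step we replaced $\Omega$ by the disc $B(b,1)$ of equal area. This strictly increases the integral unless $b=0$.

Let $\omega$ be smooth with $\omega=0$ on $[0,1]$, $\omega=1$ on $[2,\infty)$ and $0\le\omega\le1$. For $2\eps<1-|b|$ the function $w=\omega(|\varphi-b|/\eps)/h$ belongs to $W^{1,p}(\Omega)$. Stokes' formula $\oint_{\partial\Omega}w\,dx=2i\int_\Omega w_{\bar x}$ and \eqref{bdry} give
\[
\pi=-\frac12\int_\Omega\omega\Big(\frac{|\varphi-b|}{\eps}\Big)\frac{\varphi_{\bar x}}{h^3}+R_\eps,\qquad
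|R_\eps|\le C\eps^{-3/2}\int_{\{|\varphi-b|\le2\eps\}}\|\nabla\varphi\| .
\]
Using $\|F\|=\Theta^{1/6}J^{5/6}$ and \eqref{area} once more, we find
\[
|R_\eps|\le C\eps^{-3/2}\Big(\int_\Omega\Theta\Big)^{1/6}(8\pi\eps^2)^{5/6}=O(\eps^{1/6}).
\]
By \eqref{hold} and dominated convergence,
\begin{equation}\label{ident}
2\pi=-\int_\Omega\frac{\varphi_{\bar x}}{h^3}.
\end{equation}
Together with \eqref{hold} this gives $\int_\Omega\Psi\ge(4\pi)^6/(20\pi)^5=4\pi/5^5$. By \eqref{star}, equality holds for $\varphi_*$.

Conversely, suppose that equality holds. Then $b=0$, the integrand in \eqref{ident} is real and nonpositive a.e., and equality in H\"older's inequality gives $\Psi=5^{-6}J|\varphi|^{-9/5}$. Therefore
\begin{equation}\label{eqcase}
\varphi_{\bar x}=-\frac1{10}\,J\,|h|^{-3/5}\,\frac{h^3}{|h|^3}\quad\text{a.e.}
\end{equation}
Normalize $g(a)=0$ in Lemma \ref{cover}. Then $f(\zeta)$ is a unimodular multiple of $\zeta^2$, so $h$ is a unimodular multiple of $g$. Thus $h$ is a homeomorphism of $\overline\Omega$ which fixes $\partial\Omega$ pointwise. Let $J_h$ be its Jacobian. Since $\varphi_{\bar x}=2hh_{\bar x}$ and $J=4|h|^2J_h$, equation \eqref{eqcase} becomes
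\[
h_{\bar x}=-G(h)\,J_h,\qquad G(\zeta)=\tfrac15|\zeta|^{-8/5}\zeta^2 .
\]
Let $v=h^{-1}$ and $\psi\in C_c^\infty(\Omega\setminus\{0\})$. The integral of the exact form $d(x\,\psi(h)\,dh)$ over $\Omega$ vanishes. With a change of variables we obtain
\[
\int_\Omega v\,\psi_{\bar\zeta}=\int_\Omega x\,\psi_{\bar\zeta}(h)\,J_h=\int_\Omega\psi(h)\,h_{\bar x}=-\int_\Omega\psi\,G .
\]
So $v_{\bar\zeta}=G$ in $\Omega\setminus\{0\}$ in the sense of distributions. The map $|\zeta|^{2/5}\zeta$ solves the same equation. The difference of the two is holomorphic in $\Omega\setminus\{0\}$, continuous on $\overline\Omega$ and zero on $\partial\Omega$, so it vanishes. Hence $h=|x|^{-2/7}x$ and $\varphi=\varphi_*$.
\end{proof}

\subsection{Construction of the energy}
Let $V$ be as in Lemma \ref{trunc} and put $d=V(\id)/4$. Choose a smooth, even, convex function $m$ with $m(s)=|s|$ for $|s|\ge d$, and define the smoothed maximum
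\[
M(s,t)=\tfrac12\big(s+t+m(s-t)\big).
\]
This function is convex, and its partial derivatives lie in $[0,1]$. It satisfies $\max\{s,t\}\le M(s,t)\le\max\{s,t\}+d$, and it equals $\max\{s,t\}$ if $|s-t|\ge d$. Fix $\eps_1>0$ with $\eps_1\Theta\le d$ on $\mathcal C$ and set
\begin{equation}\label{W}
W=M\big(M(\eps_1\Psi,\,10^{-4}\eps_1\Theta),\,V\big).
\end{equation}

\begin{lemma}\label{props}
The energy \eqref{W} is smooth, objective, isotropic and polyconvex, and it has the following properties.
\begin{itemize}
\item[i)] $W=\WeH$ on $\mathcal C$, and $W\ge W(\id)$.
\item[ii)] $c\,(1+\|F\|^p+\Theta)\le W\le C\,(1+\|F\|^p+\Theta)$ with $c>0$, and \eqref{control} holds.
\item[iii)] $W\ge\eps_1\Psi$, with equality in a neighbourhood of every sufficiently small $F$ with $K=\frac75$.
\end{itemize}
\end{lemma}
\begin{proof}
Polyconvexity is preserved by the convex nondecreasing function $M$. On $\mathcal C$ the inner term in \eqref{W} is at most $2d$, while $V\ge4d$. This proves i).

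The two-sided bound in ii) follows from \eqref{KT} and \eqref{Vb}. Differentiation shows that $\|D\Psi\,F^T\|$, $\|F^TD\Psi\|$, $\|D\Theta\,F^T\|$ and $\|F^TD\Theta\|$ are at most $C\Theta$. With \eqref{Vb} and \eqref{KT} this gives \eqref{control}.

For $K=\frac75$ we have $\Psi=(2/37)^3\,\Theta$, and $(2/37)^3>10^{-4}$. If $F\to0$ with $K=\frac75$, then $\Theta\to\infty$ while $V$ stays bounded. So $\eps_1\Psi$ eventually exceeds both other arguments in \eqref{W} by more than $d$. This proves iii).
\end{proof}

\subsection{The main statement}
\begin{theorem}\label{main}
Let $W$ be the energy \eqref{W}. For all sufficiently small $\alpha>0$, the problem
\[
\min\{I(\varphi):\ \varphi\in\A,\quad\varphi(x)=\alpha x^2\ \text{on }\partial\Omega\}
\]
has the unique solution $\varphi(x)=\alpha|x|^{-4/7}x^2$. It satisfies
\[
\det\nabla\varphi(x)=\tfrac{20}{7}\alpha^2|x|^{6/7},\qquad \|S_1(\nabla\varphi(x))\|\ge c\,\alpha^{-5}|x|^{-15/7}
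\]
with $c>0$. In particular, the Jacobian is not bounded away from zero, the stress is not integrable near the origin, and $\varphi$ is not a weak solution of the equilibrium equation.
\end{theorem}
\begin{proof}
The function $\Psi$ is homogeneous of degree $-4$. A competitor $\varphi$ of finite energy has $\int_\Omega\Theta<\infty$ by Lemma \ref{props} ii). Hence Proposition \ref{sharp}, applied to $\varphi/\alpha$, gives
\[
I(\varphi)\ge\eps_1\int_\Omega\Psi(\nabla\varphi)\ge\eps_1\alpha^{-4}\,\frac{4\pi}{5^5},
\]
and the second inequality is strict unless $\varphi=\alpha\varphi_*$. For small $\alpha$, \eqref{star} and Lemma \ref{props} iii) show that $W=\eps_1\Psi$ near each matrix $\alpha\nabla\varphi_*(x)$, $x\ne0$. Thus $\alpha\varphi_*$ attains the lower bound and is the only minimizer.

At these matrices Euler's identity gives $\langle S_1(F),F\rangle=-4\eps_1\Psi(F)$. So $\|S_1(F)\|\ge4\eps_1\Psi(F)/\|F\|$, and the estimate follows from \eqref{star}. Finally, $15/7>2$.
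\end{proof}

\begin{remark}\rm
Since \eqref{control} holds, Ball's derivation of the spatial equilibrium equation and the energy-momentum equation applies to this minimizer. These two equations therefore do not imply \eqref{EL}, even for unique global minimizers of class $C^1$.
\end{remark}

\begin{remark}\rm
The failure is not caused by a loss of ellipticity. Write $Fx=F_+x+F_-\bar x$, so that $J=|F_+|^2-|F_-|^2$ and $\Psi=64|F_-|^6/J^5$. For $F_-\ne0$, the Hessian of $\Psi$ in the variables $(F_-,J)$ is positive semidefinite, with kernel spanned by $(F_-,J)$. Suppose that a rank-one direction $H$ changes these variables at the rate $t\,(F_-,J)$. Then $|H_+|=|H_-|=|t||F_-|$ and $2\,{\rm Re}(\overline{F_+}H_+)=t\,(|F_+|^2+|F_-|^2)$. Since $|F_+|>|F_-|$, this forces $t=0$ and $H=0$. So $W$ is strongly elliptic at $\nabla\varphi(x)$ for every $x\ne0$.
\end{remark}

\section{Persistence of the singularity for every polynomial blow-up rate}\label{persist}
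In this section we fix any $q\ge\frac12$ and put
\[
\sigma=q+\tfrac12,\qquad L=\frac{2\sigma}{\sigma+1}\in[1,2),\qquad \gamma=\frac2L=1+\frac1\sigma .
\]
We also fix an integer $n>\sigma+1$ and define
\[
\vartheta=\Big(K+\frac1K-L-\frac1L\Big)_+,\qquad \Phi=\vartheta^nJ^{1-n}.
\]
The function $\Phi$ is polyconvex by Lemma \ref{persp}, and it vanishes exactly when $K\le L$. For $s=K-L>0$ we have $\vartheta=s\,(1-\frac1{KL})\ge s^2/(s+L)$. Hence
\begin{equation}\label{KL}
(K-L)_+\le\vartheta+\sqrt{2\vartheta}.
\end{equation}

\subsection{Decay of the Jacobian at a branch point}
\begin{lemma}\label{decay}
There are $\eps_0,C_0>0$, depending only on $q$ and $n$, with the following property. Let $B=B(a,\rho)$, and let $\varphi\in W^{1,p}(B,\R^2)$ have $J>0$ a.e.\ and a branch point at $a$. If
\begin{equation}\label{small}
[\Phi]_B\,[J]_B^{\,n-1}\le\eps_0,
\end{equation}
then $[J]_{B(a,r)}\le C_0\,[J]_B\,(r/\rho)^{2/\sigma}$ for all $0<r\le\rho$.
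\end{lemma}
\begin{proof}
By scaling we may take $B=\Omega$. Write $B_r=B(0,r)$. Since $\vartheta=\Phi^{1/n}J^{1-1/n}$, H\"older's inequality gives
\begin{equation}\label{th}
[\vartheta]_{B_r}\le[\Phi]_{B_r}^{1/n}\,[J]_{B_r}^{1-1/n}.
\end{equation}
In particular $K\in L^1$. So $\varphi=f\circ g$ with $g(\Omega)=\Omega$, $g(0)=0$ and $f(\zeta)=c_0+\sum_{j\ge2}c_j\zeta^j$. Let $H(r)=\max_{|x|\le r}|g(x)|$ for $r<1$. The area formula gives
\begin{equation}\label{AH}
\int_{B_r}J=\int_{g(B_r)}|f'|^2\le\pi\sum_{j\ge2}j|c_j|^2H(r)^{2j}\le H(r)^4\int_\Omega J .
\end{equation}

We estimate $H(r)$ by the classical length-area method. Let $w$ map $\Omega\setminus g(\overline{B_r})$ conformally onto $\{1<|w|<e^m\}$. Put $u=w\circ g$, and let $\overline K(s)$ be the mean of $K$ over the circle $|x|=s$. For a.e.\ $s\in(r,1)$ the map $u$ is absolutely continuous on this circle and winds once around $0$. Its tangential derivative satisfies $|\partial_\tau u|^2\le KJ_u$. Therefore
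\[
4\pi^2\le\Big(\int_{|x|=s}\frac{|\partial_\tau u|}{|u|}\Big)^2\le2\pi s\,\overline K(s)\int_{|x|=s}\frac{J_u}{|u|^2}.
\]
The integral of $J_u/|u|^2$ over $\{r<|x|<1\}$ equals $2\pi m$. With Theorem \ref{gr} we obtain
\[
\int_r^1\frac{ds}{s\,\overline K(s)}\le m\le\log\frac4{H(r)} .
\]
Now $1/\overline K\ge1/L-(\overline K-L)_+$. Hence $H(r)\le4r^{1/L}e^{X(r)}$, where
\[
X(r)=\frac1{2\pi}\int_{r<|x|<1}\frac{(K-L)_+}{|x|^2}\,dx .
\]
Since $4/L-2=2/\sigma$, inequality \eqref{AH} becomes
\begin{equation}\label{JX}
[J]_{B_r}\le256\,e^{4X(r)}\,[J]_\Omega\,r^{2/\sigma}.
\end{equation}

It remains to show that $X\le1$. Let $r_j=2^{-j}$ and $m_j=[\vartheta]_{B_{r_j}}$. By \eqref{KL} and Jensen's inequality,
\[
X(r_{j+1})-X(r_j)\le2\big(m_j+\sqrt{2m_j}\,\big).
\]
If $X(r_j)\le1$, then \eqref{small}, \eqref{th}, \eqref{JX} and $[\Phi]_{B_r}\le r^{-2}[\Phi]_\Omega$ give
\[
m_j\le256\,e^4\,\eps_0^{1/n}\,r_j^{\,\beta},\qquad \beta=\frac2n\Big(\frac{n-1}{\sigma}-1\Big)>0 .
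\]
Choose $\eps_0$ so small that the resulting bounds for the increments of $X$ have sum at most one. Since $X(r_0)=0$, induction gives $X(r_j)\le1$ for all $j$. As $X$ is monotone, the lemma follows from \eqref{JX}.
\end{proof}

\subsection{Deformations of low energy}
We now consider polyconvex energies $W\in C^1(\GL)$ which satisfy, with constants $c,C>0$,
\begin{itemize}
\item[(H1)] $W\ge c\,(\|F\|^p+J^{-q}+\Phi)-C$,
\item[(H2)] $W\le CJ^{-q}$ whenever $K=L$ and $\|F\|\le1$,
\item[(H3)] $\|DW\|\ge c\,J^{-\sigma}-C\,(1+\|F\|^p)$.
\end{itemize}

\begin{lemma}\label{ex}
The following objective and isotropic energies are polyconvex and satisfy {\rm (H1)--(H3)}:
\begin{itemize}
\item[i)] for any $q\ge\frac12$, the smooth energy $V+\chi(J^{-q})+\chi(\Phi)$, which equals $\WeH$ on $\mathcal C$;
\item[ii)] for $q=\frac12$, $n=3$ and $p=4$, the real-analytic, strictly polyconvex energy
\[
\frac{(\|F\|^2-2\det F)^3}{(\det F)^5}+\frac1{\sqrt{\det F}}+\frac{\|F\|^4}{16},
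\]
which is stress-free at $\id$.
\end{itemize}
\end{lemma}
\begin{proof}
In case ii) we have $L=1$ and $\Phi=\Psi$. Polyconvexity, (H1) and (H2) follow from Lemmas \ref{persp} and \ref{trunc}. For (H3) we use $\|DW\|\ge-\partial W/\partial\lambda_2$. Both $\K$ and $\Phi$ are nonincreasing in $\lambda_2\le\lambda_1$, and
\[
-\frac{\partial J^{-q}}{\partial\lambda_2}=q\,J^{-q-1}\lambda_1\ge q\,J^{-\sigma}.
\]
In case i) we have $\chi'(J^{-q})=1$ for small $J$, and $J^{-\sigma}$ is bounded for the other values of $J$. The remaining terms have derivatives bounded by $C(1+\|F\|^p)$.
\end{proof}

We call $\varphi\in\A$ \emph{singular} if there is a point $a\in\Omega$ with $[J]_{B(a,r)}=O(r^{2/\sigma})$ as $r\to0$. By Jensen's inequality we then have
\[
\int_{B(a,r)}J^{-\sigma}\ge\pi r^2\,[J]_{B(a,r)}^{-\sigma}\ge c'>0\qquad\text{for all small }r .
\]
So $J^{-\sigma}$ is not integrable near $a$, and by (H3) neither is $S_1(\nabla\varphi)$. \emph{A singular deformation is not a weak solution, and its Jacobian is not bounded away from zero.}

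For $|z|\le\frac12$ and $\alpha>0$ consider the comparison maps
\[
\varphi^z(x)=\alpha\,|x-z|^{\gamma-2}(x-z)^2 .
\]
They have $K=L$ and $J=2\gamma\alpha^2|x-z|^{2/\sigma}$. Since $q<\sigma$, condition (H2) gives
\begin{equation}\label{up}
I(\varphi^z)\le C_1\alpha^{-2q}\qquad\text{for }\alpha\le\tfrac15 .
\end{equation}

\begin{theorem}\label{low}
Let $W$ be polyconvex and satisfy {\rm (H1)--(H3)}. There is $c_1>0$ such that for every sufficiently small $\alpha>0$ there is $\delta>0$ with the following property. Every $\varphi\in\A$ with
\[
I(\varphi)\le E_\alpha:=c_1\alpha^{-2(n-1)}\qquad\text{and}\qquad\max_{x\in\partial\Omega}|\varphi(x)-\alpha x^2|\le\delta
\]
is singular.
\end{theorem}
\begin{proof}
By (H1), the bound $I(\varphi)\le E_\alpha$ implies $\int_\Omega\Phi\le E':=(E_\alpha+C\pi)/c$. By \eqref{th} it also implies $K\in L^1(\Omega)$.

\emph{Step 1: exact boundary values.} Suppose that $\varphi=\alpha x^2$ on $\partial\Omega$. By Lemma \ref{cover}, $\varphi$ has a branch point $a\in\Omega$. Extend $\varphi$ by $\varphi^0$ outside $\Omega$; there $\Phi=0$. For $B=B(a,1)\subset B(0,2)$ we get
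\[
[\Phi]_B\le\frac{E'}{\pi},\qquad [J]_B\le\frac1\pi\int_{B(0,2)}J=2\cdot4^\gamma\alpha^2\le32\,\alpha^2 .
\]
If $c_1$ and $\alpha$ are small enough, then \eqref{small} holds. Lemma \ref{decay} shows that $\varphi$ is singular at $a$.

\emph{Step 2: nearby boundary values.} Fix such $c_1$ and $\alpha$, and suppose that no $\delta$ works. Then there are non-singular maps $\varphi_j\in\A$ with $I(\varphi_j)\le E_\alpha$ whose boundary values converge uniformly to $\alpha x^2$. By (H1) and Theorem \ref{ball}, a subsequence converges weakly in $W^{1,p}$ and uniformly to a map $\varphi$ covered by Step 1. Let $a$ be its branch point and $b=\varphi(a)$. Because $\varphi$ is singular at $a$ and $n-1>\sigma$, we can fix $\rho$ with $B(a,2\rho)\subset\Omega$ and
\begin{equation}\label{rho}
\frac{E'}{\pi\rho^2}\Big(\frac1{\pi\rho^2}\int_{B(a,2\rho)}\det\nabla\varphi\Big)^{n-1}<\eps_0 .
\end{equation}

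We claim that for large $j$ the map $\varphi_j$ has a branch point $a_j\in B(a,\rho)$. Near $a$ we can write $\varphi=b+h^2$ with a homeomorphism $h$. Choose $s>0$ so small that $h$ maps a closed neighbourhood $\overline D\subset B(a,\rho)$ of $a$ onto $\{|\zeta|^2\le s\}$. For large $j$ we have $|\varphi_j-\varphi|<s/8$. Then
\[
N=\{x\in D:\ |\varphi_j(x)-b|<s/2\}
\]
is relatively compact in $D$ and contains the closed Jordan domain $D'=\{x\in D:|h|^2\le s/4\}$. Suppose that $\varphi_j$ had no branch point in $D$. Then $\varphi_j:N\to B(b,s/2)$ would be a proper local homeomorphism, hence a covering of a disc. It would be injective on each component of $N$, and in particular on $D'$. But $\varphi_j(\partial D')$ winds twice around $b$, which a Jordan curve cannot do. This proves the claim.

We have $B(a_j,\rho)\subset B(a,2\rho)$, and the Jacobians converge weakly. So \eqref{rho} implies \eqref{small} for $\varphi_j$ on $B(a_j,\rho)$ when $j$ is large. By Lemma \ref{decay} the map $\varphi_j$ is singular, a contradiction.
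\end{proof}

\section{The static problem}
We apply Theorem \ref{low} to the minimization problem considered in \cite{NLGMS},
\begin{equation}\label{P}
\min\{I(\varphi):\ \varphi\in\A,\quad\varphi=\varphi_0\ \text{on }\Gamma_D\},
\end{equation}
where $\Gamma_D\subset\partial\Omega$ is nonempty and relatively open, and the rest of the boundary is free.

\begin{theorem}\label{static}
Let $W$ be polyconvex and satisfy {\rm (H1)--(H3)}, and let $\alpha>0$ be sufficiently small.
\begin{itemize}
\item[i)] Let $\Gamma_D=\partial\Omega$. For all data $\varphi_0$ in a $C^1(\partial\Omega)$-neighbourhood of $\alpha x^2$, problem \eqref{P} has minimizers, and all of them are singular.
\item[ii)] There are an open arc $\Gamma_D$ and a smooth orientation-preserving diffeomorphism $\varphi_0$ of $\R^2$ for which problem \eqref{P} has minimizers, and all of them are singular.
\end{itemize}
In both cases the minimum is at most $2C_1\alpha^{-2q}$. On the other hand, every competitor which is a weak solution, or whose Jacobian is locally bounded away from zero, has energy greater than $c_1\alpha^{-2(n-1)}$. The ratio of the second bound to the first tends to infinity as $\alpha\to0$.
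\end{theorem}
\begin{proof}
Since $n-1>q$, we may assume that $2C_1\alpha^{-2q}<E_\alpha$. By Theorems \ref{ball} and \ref{low} it suffices to check two things in each case: some competitor has energy at most $2C_1\alpha^{-2q}$, and every competitor with $I\le E_\alpha$ is within $\delta$ of $\alpha x^2$ on $\partial\Omega$.

i) The second condition holds in a small neighbourhood. For the first, add to $\varphi^0$ an extension of $\varphi_0-\alpha x^2$ which is small in $C^1$ and vanishes for $|x|\le\frac12$. On $\{\frac12\le|x|\le1\}$ the gradient of $\varphi^0$ stays in a compact subset of $\GL$. So the energy changes arbitrarily little, and \eqref{up} applies.

ii) Choose a small real $z>0$ such that $|\varphi^z-\alpha x^2|\le\delta/2$ on $\partial\Omega$. The restriction of $\varphi^z$ to $\partial\Omega$ is a smooth immersion. Two distinct points $x,x'$ have the same image only if $x+x'=2z$. On the unit circle this happens only for the pair $x_\pm=z\pm i\sqrt{1-z^2}$.

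Let $\Gamma_D$ be the complement of a short closed arc centred at $x_+$. Then $\varphi^z$ embeds the compact arc $\overline{\Gamma_D}$ smoothly into the plane. By the isotopy extension theorem, this embedding is the restriction of an orientation-preserving diffeomorphism $\varphi_0$ of $\R^2$. The map $\varphi^z$ is a competitor and satisfies \eqref{up}.

By (H1) and Morrey's inequality, all maps with $I\le E_\alpha$ have a common modulus of continuity on $\overline\Omega$. If the removed arc is short enough, each such competitor is therefore within $\delta/2$ of $\varphi^z$ on all of $\partial\Omega$.
\end{proof}

\begin{remark}\rm
An orientation-preserving map with finitely many affine pieces has Jacobian bounded away from zero. In the problems of Theorem \ref{static}, such maps therefore cannot approach the minimal energy. In case ii) the same is true of smooth diffeomorphisms, although the data come from one.
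\end{remark}

\section{Summary and open problems}
We have obtained the following results in plane elastostatics.
\begin{itemize}
\item A smooth, objective, isotropic, polyconvex energy with two-sided standard growth and the stress control \eqref{control} can have a unique minimizer with vanishing Jacobian and non-integrable stress at an interior point.
\item Without \eqref{control}, the same failure occurs for blow-up rates $(\det F)^{-q}$ of arbitrarily high order, for an open set of Dirichlet data, and for a mixed problem with injective data. In these problems there is an energy gap between minimizers and weak solutions.
\item In both cases the energy may coincide with $\WeH$ on any prescribed compact subset of $\GL$. Polyconvexity, polynomial coercivity and the response on a bounded range of strains therefore cannot, by themselves, justify the weak equilibrium equation.
\end{itemize}
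Two questions are not settled here. First, our minimizers overlap themselves near a branch point. Our argument says nothing about planar minimizers which are homeomorphisms, or about minimization under a non-interpenetration constraint. Second, $\WeH$ itself grows faster than every power of $1/\det F$ and does not fall under our theorems. Whether its minimizers always satisfy \eqref{EL} remains open.

\end{document}
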